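\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathsf r}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Minimal surfaces with area below $8\pi$]{Large genus minimal surfaces in $\Sph^3$ with area below $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all large $\gamma$, the Lawson surface $\xi_{\gamma,1}$ is the unique minimal surface of genus $\gamma$ and least area in $\Sph^3$, as conjectured by Kusner. Every other minimal surface of genus $\gamma$ and area below $8\pi$ is a reflection-symmetric doubling of an equator, with area at least $8\pi-e^{-(1-o(1))\sqrt\gamma}$, and this rate is sharp. In particular, below $8\pi$ only the Lawson surfaces desingularize two distinct great spheres, as Kapouleas suggested. No symmetry or spectral hypothesis is made.
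\end{abstract}
\maketitle

\section{Introduction}

Lawson's minimal surfaces $\xi_{\gamma,1}\subset\Sph^3$ \cite{La} converge as $\gamma\to\infty$ to two orthogonal great spheres, and by \cite{HHT} their areas satisfy
\begin{equation}\label{lawson}
|\xi_{\gamma,1}|=8\pi-\frac{4\pi\log2}{\gamma}+O(\gamma^{-2}).
\end{equation}
Kusner \cite{Ku} conjectured that $\xi_{\gamma,1}$ has the least area among minimal surfaces of genus $\gamma$, and the least Willmore energy among all surfaces of that genus. This is known for $\gamma=1$ \cite{MN}. The minimal Willmore energy tends to $8\pi$ as $\gamma\to\infty$ \cite{KLS}, and Kusner--Wang \cite{KuW} recently proved that $\xi_{\gamma,1}$ is a local minimizer.

There are many competitors with area below $8\pi$, produced by gluing \cite{Ka2,KM} and by equivariant eigenvalue optimization \cite{KKMS}. Karpukhin, McGrath and Stern \cite[Theorem 1.4]{KMS} showed that in large genus the surfaces of \cite{KKMS} have area at least $|\xi_{\gamma,1}|$, and that those of generic type have area at least $8\pi-e^{-c\sqrt\gamma}$. Their proof uses test metrics, so it applies only to eigenvalue maximizers. Here we treat all minimal surfaces.

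\subsection{Main results}

\begin{theorem}\label{kusner}
There is $\gamma_0$ such that every closed orientable immersed minimal surface $M$ in $\Sph^3$ of genus $\gamma\ge\gamma_0$ satisfies $|M|\ge|\xi_{\gamma,1}|$, with equality only if $M$ is congruent to $\xi_{\gamma,1}$.
\end{theorem}

This follows from \eqref{lawson} and the next theorem. We call $M$ a \emph{bigraph} over a great sphere $S$ if it is invariant under reflection in $S$ and each half is a graph over a domain in $S$. Bigraphs are basic reflection surfaces in the sense of \cite{KKMS}.

\begin{theorem}\label{main}
For each $\varepsilon>0$ there is $\gamma_0$ with the following property. Let $M\subset\Sph^3$ be a closed minimal surface of genus $\gamma\ge\gamma_0$ with $|M|<8\pi$, not congruent to $\xi_{\gamma,1}$. Then $M$ is a bigraph over a great sphere, lies within distance $e^{-(1-\varepsilon)\sqrt\gamma/2}$ of it, and satisfies
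\[
e^{-(1+\varepsilon)\gamma/2}\le 8\pi-|M|\le e^{-(1-\varepsilon)\sqrt\gamma}.
\]
There are such surfaces with $8\pi-|M|=e^{-(1+o(1))\sqrt\gamma}$ as $\gamma\to\infty$.
\end{theorem}

In large genus, the left inequality removes the first-eigenfunction hypothesis from the area bound in \cite[Theorem 1.5 and Remark 1.6]{KMS}. Theorem \ref{main} also settles \cite[Conjecture 1.8]{KMS}, which originates in questions of Kapouleas \cite[Section 4]{Ka1}.

\begin{corollary}
A varifold limit of minimal surfaces in $\Sph^3$ with area below $8\pi$ and genus tending to infinity is a great sphere of multiplicity two or a pair of orthogonal great spheres. In the second case, all but finitely many of the surfaces are congruent to Lawson surfaces $\xi_{\gamma,1}$.
\end{corollary}

Earlier characterizations of $\xi_{\gamma,1}$, such as \cite{KW,KLW}, assume a symmetry group whose order grows with $\gamma$.

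\subsection{$\bar\lambda_1$-extremal surfaces}

Let $(M,\Gamma)$ be a basic reflection pair as in \cite[Theorem 1.1]{KMS}, and let $\Lambda_1(M,\Gamma)$ be the supremum of the area-normalized first eigenvalue over $\Gamma$-invariant metrics. By \cite[Theorem 8.7]{KKMS}, it is attained by an equivariant minimal embedding in $\Sph^3$ of area $\frac12\Lambda_1(M,\Gamma)<8\pi$. For pairs of Scherk type this area is at most $8\pi-c/\gamma$ \cite[Theorem 1.5]{KMS}. Theorem \ref{main} therefore gives, in large genus, the equality underlying \cite[Conjecture 1.7]{KMS}.

\begin{corollary}
If $(M,\Gamma)$ is of Scherk type and its genus $\gamma$ is large, then $\Lambda_1(M,\Gamma)=2|\xi_{\gamma,1}|$, and the extremal surface is $\xi_{\gamma,1}$.
\end{corollary}

Our proofs use compactness and give no explicit $\gamma_0$. They do not address small genus, the Willmore version of Kusner's conjecture, or the free boundary problems of \cite{KMS}.

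\subsection{Methods and earlier work}

We use the following theorem from a recent preprint of Bi. Meeks--Wolf \cite{MW} had proved it for surfaces with infinite symmetry group. It enters once, in Section \ref{Sunique}.

\begin{theorem}[{\cite[Theorem 1.1]{Bi}}]\label{bi}
A connected, properly embedded minimal surface without boundary in $\R^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface.
\end{theorem}

Alexandrov reflection, which is used in \cite{MW,Bi}, has no starting position for a closed minimal surface in $\Sph^3$. We obtain symmetry instead from an infinitesimal version of continuous Steiner symmetrization, an idea used for elliptic equations by Brock \cite{Br}. Our analysis near two crossing spheres is in the tradition of Allard--Almgren \cite{AA} and Simon \cite{Si}, but it must be uniform as the angle tends to zero.

For doublings, the balancing and matching conditions and the area formula that we derive are those of the linearized doubling constructions \cite{Ka2,KM}; see also \cite{Tr} for balancing in weak limits. The new point is that every doubling obeys them.

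\subsection{Organization}

Section \ref{Sblow} describes blow-up limits. Section \ref{Sflat} studies nearly flat bigraphs, and Section \ref{Scross} shows that closeness to two crossing spheres persists to small scales. Reflection symmetry is proved in Section \ref{Ssym}. Section \ref{Sdouble} treats limits of multiplicity two. Section \ref{Sunique} treats transverse limits and completes the proof of Theorem \ref{main}.

\section{Monotonicity and blow-up limits}\label{Sblow}

From now on $M\subset\Sph^3\subset\R^4$ is a closed minimal surface with $|M|<8\pi$. It is connected, and it is embedded by \cite{LY}. We usually work with sequences $M=M_j$, suppress the index, and pass to subsequences without comment.

Write $x$ for the position vector, $\nu$ for the unit normal, and $x_p=\langle x,p\rangle$, $\nu_p=\langle\nu,p\rangle$. With $\Delta=\dv\nabla$,
\begin{equation}\label{basic}
\Delta x_p=-2x_p,\qquad \Delta\nu_p=-|A|^2\nu_p,\qquad |\nabla\nu_p|=|A||\nabla x_p|/\sqrt2 .
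\end{equation}
Given $p\in\Sph^3$, let $\rr=\dist(p,\cdot)$ and $\nu_\rr=\langle\nu,\partial_\rr\rangle=-\nu_p/\sin\rr$. For $r\le\pi/2$ define the density deficit
\[
\D(p,r)=2-\frac1{\pi\sin^2r}\int_{M\cap B_r(p)}x_p .
\]
For $t=x_p$ we have $\dv(F(t)\nabla t)=((1-t^2)F)'-F'\nu_p^2$. Take $F=(1-t^2)^{-1}$, and then $F=(1+t)^{-1}$ on the hemispheres about $\pm p$. This gives
\begin{align}
\D(p,r_1)-\D(p,r_2)&=\frac1\pi\int_{M\cap B_{r_2}\setminus B_{r_1}}\frac{\cos\rr}{\sin^2\rr}\,\nu_\rr^2,\label{mono}\\
4\pi\D(p,\pi/2)&=8\pi-|M|+\int_M\frac{\nu_p^2}{(1+|x_p|)^2}.\label{top}
\end{align}
Thus $\D(p,\cdot)$ is positive and nonincreasing.

A \emph{blow-up at $(p_j,r_j)$}, where $r_j\to0$, is a varifold limit of $r_j^{-1}\exp_{p_j}^{-1}(M_j)$ in $\R^3$. Its area ratios are at most two.

\begin{lemma}\label{limits}
A blow-up is either a sum of two planes with a common point, possibly equal, or a smooth properly embedded surface to which the convergence is smooth with multiplicity one. Unless it is empty or a plane of multiplicity one, it has density two at infinity. If it is smooth and disconnected, it is a pair of parallel planes.

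If the genus of $M_j$ tends to infinity, a subsequence converges to a sum $S_1+S_2$ of two great spheres, possibly equal.
\end{lemma}
\begin{proof}
By \cite{Wh}, varifold convergence of minimal surfaces without boundary implies convergence of the associated flat chains mod $2$. So the limits, and their tangent cones at points or at infinity, are cycles mod $2$.

The link of such a cone is a geodesic network of length at most $4\pi$, with even degree at each vertex. If it has no vertex and no multiple edge, the cone is a plane. Otherwise the cone has density two along a ray, so it is invariant in that direction. It then consists of four balanced half-planes, which form two planes.

All densities are therefore one or two. At points of density one Allard's theorem applies. At a point of density two, equality holds in the monotonicity formula, so the limit is a cone about that point. In $\Sph^3$ we use \eqref{mono} and \eqref{top} for this step, and smooth convergence is excluded by the genus. Finally, if a smooth blow-up has two components, each has density one at infinity and is a plane.
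\end{proof}

\section{Nearly flat bigraphs}\label{Sflat}

Let $S=\Sph^3\cap\{x_4=0\}\subset\R^3$. We use the coordinates
\[
S\times\R\ni(\omega,t)\mapsto(\omega+te_4)/\sqrt{1+t^2},
\]
in which graphs of linear functions are great spheres. For $u\colon S\to\R$ and $V\colon S\to\R^3$ put
\[
Du=\nabla u+u\omega,\qquad \Div V=\dv V^\top+2V\cdot\omega .
\]
These are the Euclidean gradient and divergence of the homogeneous extensions of degree $1$ and $0$. In particular $\Div Du=\Delta u+2u$.

A bigraph has the form $M=\{t=\pm u(\omega):\omega\in\overline\Omega\}$, with $u>0$ in $\Omega$ and $u=0$ on $Z=\partial\Omega$. Extend $u$ by zero to $K=S\setminus\Omega$. The $\gamma+1$ components of $K$ are the \emph{holes}. Let $\mu$ be length measure on $Z$, and set
\[
W=\sqrt{1+|Du|^2},\qquad \zeta=Du/W,\qquad T=1_\Omega(WI-\zeta\otimes Du).
\]
For a Killing field $Y$ of $S$, let
\[
J_Y[u]=1_\Omega(1+u^2)^{-3/2}\big(WY-(Y\cdot\nabla u)\nabla u/W\big)
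\]
be the Noether current of the area integrand $W(1+u^2)^{-3/2}$. The cone over $M$ is minimal and meets $\R^3$ orthogonally. Hence, as distributions on $S$,
\begin{equation}\label{laws}
\Div\zeta=\mu,\qquad \Div T=0,\qquad \dv J_Y[u]=0 .
\end{equation}

\subsection{Linear limits}

Let $a=a_j\to0$. A sequence of bigraphs is \emph{globally flat} if $u\le Ca$ on $S$. It is \emph{locally flat at $(p_j,r_j)$}, where $p_j\in S$ and $r_j\to0$, if $\overline\Omega$ meets $B_{r_j/2}(p_j)$ and, after all lengths are divided by $r_j$, the functions $u/a$ are locally bounded on a disc $B_R(p_j)$, $1\le R\le\infty$. In that case we work in the rescaled units. Put $\kappa=1$ in the global case and $\kappa=0$ in the local case, where the limit of $D$ is $\nabla$.

\begin{prop}\label{linear}
Along a flat sequence, $u/a\to U\ge0$ in $L^2_{\rm loc}$ and $\mu/a\to\mu_\infty=(\Delta+2\kappa)U$. Moreover, the following hold on compact sets.
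\begin{enumerate}
\item[(i)] $\int(W-1)\le Ca^2$, each hole has perimeter $o(a)$, and $|K|=o(a^2)$. Also $\limsup\sup_{B_s}u/a\le C_0\sup_{B_{2s}}U$ for an absolute constant $C_0\ge1$.
\item[(ii)] With $g$ the metric of $S$, we have as measures
\[
a^{-2}\zeta\otimes Du\to\Pi:=DU\otimes DU+\tfrac12U\mu_\infty\,g,\qquad
a^{-2}(T-I)\to\tfrac12(\tr\Pi)I-\Pi .
\]
\item[(iii)] $U$ is locally Lipschitz. In the local case $(\partial_zU)^2$ is holomorphic. In the global case $U$ is either positive or the absolute value of a linear function.
\end{enumerate}
\end{prop}

We will often use one observation. If $U$ is subharmonic on a disc and $(\partial_zU)^2$ is constant, then $U$ is a convex function of one variable with slope $\pm c$. So $U$ is affine, or $U=h+c|y|$ with $y$ the signed distance to a line.

\begin{proof}
Let $\chi$ be a cutoff function, and test $\Div\zeta=\mu$ with $\chi^2u$, $\chi$, and $\chi^2\min(u,\varepsilon a)$. Since $\zeta\cdot Du=W-1/W\ge|\zeta|^2$, we get locally
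\begin{equation}\label{cacc}
\int\zeta\cdot Du\le Ca^2,\qquad \mu\le Ca,\qquad \int_{\{u<\varepsilon a\}}\zeta\cdot Du\le C\varepsilon a^2 .
\end{equation}
As $|Du-\zeta|\le W-1$, the functions $u/a$ are bounded in $W^{1,1}\cap L^\infty$. This gives the convergence of $u/a$ and $\mu/a$, and $\zeta/a\rightharpoonup DU$ in $L^2$.

The measure $\mu_\infty$ has no atoms because $U$ is bounded. So each component of $Z$ has length $o(a)$. It bounds a small hole, since $\Omega$ is connected and is not contained in a hemisphere. Hence $|K|=o(a^2)$. The last part of (i) is the mean value inequality for $|x_4|$ on $M$.

A blow-up at the height scale $a$ lies in a horizontal slab, so it consists of horizontal planes by the half-space theorem. At a point where $u\ge\varepsilon a$ there are two distinct planes, and the convergence is smooth. Thus $Du\to0$ locally uniformly on $\{u\ge\varepsilon_ja\}$, if $\varepsilon_j\to0$ slowly. With \eqref{cacc} this gives
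\[
\int(W+1/W-2)=o(a^2).
\]
So the second limit in (ii) follows from the first.

Only the tangential block of the first limit needs proof. Its trace is found by testing $\Div\zeta=\mu$ with $\chi u$. For its trace-free part we use Delort's theorem \cite{De,EM}: if subharmonic functions $w_j$ converge weakly in $H^1_{\rm loc}$ to $w$, then $(\partial_zw_j)^2\to(\partial_zw)^2$ as distributions. The field $a^{-1}\zeta^\top1_{\{u>\varepsilon_ja\}}$ has divergence at least $-C$, and differs from $\nabla\max(u/a,\varepsilon_j)$ by $o(1)$ in $L^2$. So $\max(u/a,\varepsilon_j)+C|z|^2$ is subharmonic up to an error $o(1)$ in $H^1$. Delort's theorem and \eqref{cacc} now give (ii).

The term $U\mu_\infty$ cancels in the tangential block of $\frac12(\tr\Pi)I-\Pi$. Therefore $\Div T=0$ yields $|\partial_{\bar z}(\partial_zU)^2|\le C\kappa U|\nabla U|$. This proves holomorphy when $\kappa=0$. When $\kappa=1$ it gives $\nabla U\in L^s$ for all finite $s$, and then $\nabla U\in L^\infty$.

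Finally suppose $\kappa=1$ and $U(p)=0$. We use the monotonicity formula of Weiss \cite{We}. Extend $U$ and $\Pi$ homogeneously to $\R^3$, and put $H(s)=s^{-4}\int_{\partial B_s(p)}U^2$. We have $\Delta U^2=2\tr\Pi$, and $\frac12(\tr\Pi)I-\Pi$ is divergence free. These imply
\[
(sH')'=4s^{-3}\int_{\partial B_s(p)}\Big[(\partial_sU-U/s)^2+\tfrac12U\mu_\infty\,g(\partial_s,\partial_s)\Big].
\]
So $H$ is convex in $\log s$. It is bounded because $U$ is Lipschitz, hence constant. Thus $U\mu_\infty=0$, and $U$ is homogeneous about both $0$ and $p$. It follows that $U$ is a function on $p^\perp$. There $(\partial_zU)^2$ is holomorphic and homogeneous of degree zero, hence constant. The observation above completes the proof.
\end{proof}

\subsection{The size of the holes}

\begin{lemma}\label{thick}
Along a flat sequence, a hole converging to a point where $U>0$ has diameter at least $a^{1+o(1)}$.
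\end{lemma}
\begin{proof}
Centre all discs at a boundary point of the hole, and fix a large $N$. Let $m(s)$ be the mean of $u$ over $B_{s/N}$. Call $s$ \emph{thick} if $\sup_{B_s}u\le4C_0m(s)$.

We claim that there is $a_0=a_0(N)>0$ with the following property. If $s\le a_0$ is thick and $m(s)\le a_0s$, then $s/N$ is thick and $\frac12\le m(s/N)/m(s)\le2$. Indeed, a sequence of counterexamples with $a_0\to0$ is locally flat at scale $s$, with height normalized by $m(s)$. Its limit is bounded by $4C_0$ and has mean one on $B_{1/N}$. By \eqref{cacc} and holomorphy, its gradient on $B_{1/2}$ is bounded independently of $N$. So it equals $1+O(1/N)$ on $B_{2/N}$, and Proposition \ref{linear}(i) gives a contradiction.

A small fixed radius is thick, because $U$ is continuous and positive. Iterate the claim until $m(s)>a_0s$. Then $s$ is thick, and
\[
c\,a\,s^{\log2/\log N}\le m(s)\le2Na_0s .
\]
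Suppose the blow-up at this scale were a sum of two planes. The planes would be nonvertical, symmetric, and pass through the origin. This forces $m(s)\le N^{-1}\sup_{B_s}u+o(s)$, contradicting thickness. So the blow-up is smooth, and the hole has diameter at least $cs$. Let $N\to\infty$.
\end{proof}

\begin{prop}\label{holes}
Consider a flat sequence and a point $p$ with $U(p)>0$.
\begin{enumerate}
\item[(i)] If $\mu_\infty=0$ near $p$ and $\nabla U(p)\ne0$, then no holes converge to $p$.
\item[(ii)] A hole $K_0$ converging to $p$ has distance at least $a^{o(1)}$ from all other holes. If its perimeter is $2\pi\tau$, then
\[
\tau=(U(p)+o(1))\frac{a}{\log(1/a)} .
\]
\item[(iii)] If $B$ is a disc of radius $a^{1/2}$ centred in $K_0$, then
\[
2|K_0|-\int_B(W+1/W-2)=(\pi+o(1))\tau^2 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: balancing.} Rescale by a large fixed factor, so that $U>0$ on $\overline B_3$, with discs centred at a boundary point of a hole converging to $p$. The sphere now has a large radius $1/r$. By Lemma \ref{thick}, at most $a^{-o(1)}$ holes meet $B_3$, and each has perimeter $a^{1+o(1)}$.

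Let $\Gamma$ be a radial fundamental solution of $\Delta+2r^2$, and restrict $\mu$ to $B_3$. Since $\|Du-\zeta\|_{L^1}\le Ca^2$, we can write
\[
u=u_0+\Gamma*\mu+u_1,\qquad \|u_1\|_{L^s}\le C_sa^2\quad(s<2),
\]
where $(\Delta+2r^2)u_0=0$ and $u_0/a$ converges smoothly in $B_3$. At points of $B_2$ at distance $d\ge a$ from $K$, interior estimates give
\[
|\nabla^nu|\le C_na\,d^{-n},\qquad |u_1|+d|\nabla u_1|\le a^{2-o(1)}/d .
\]

Let $G\subset B_2$ be a disc, or the part of a disc on one side of a great circle, with $\dist(\partial G,K)\ge d\ge a$. Let $Y$ be a Killing field with $|Y|\le1$. The flux of $J_Y[u]$ through $\partial G$ vanishes. Up to quartic terms,
\[
J_Y[u]-Y=(\tfrac12|\nabla u|^2-r^2u^2)Y-(Y\cdot\nabla u)\nabla u .
\]
Replace $u$ by $u_0+\Gamma*\mu$ on the right, and apply the divergence theorem. The self-interaction of $1_G\mu$ cancels because $Y$ is Killing. The errors are controlled by $\int_{\partial G}\dist(\cdot,K)^{-3}\le a^{-o(1)}d^{-2}$. We obtain
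\begin{equation}\label{force}
\Big|\int_GY\cdot\nabla\big(u_0+\Gamma*(1_{G^c}\mu)\big)\,d\mu\Big|\le a^{3-o(1)}d^{-2}.
\end{equation}

\emph{Step 2: proof of (i).} We may assume that $\mu(B_3)=o(a)$ and $Y\cdot\nabla u_0\ge ca$ on $B_1$. Fix a small $\varepsilon>0$. We show by induction that $\mu(B_{2^{-n}})\le\varepsilon4^{-n}a$ as long as $2^{-n}\ge a^{1/20}$.

By the inductive hypothesis, the mass outside $B_{2^{-n}}$ generates a field of size at most $C\varepsilon a\le ca/2$ on $B_{\frac342^{-n}}$. Average \eqref{force} over the discs $G=B_s$ with $\frac12<2^ns<\frac34$ and $\dist(\partial G,K)\ge a^{1/10}$. Most radii in this range qualify, and those separating $x$ from $x'$ have measure at most $|x-x'|$. Hence
\[
ca\,\mu(B_{2^{-n-1}})\le C2^n\mu(B_{2^{-n}})^2+a^{2.7},
\]
which closes the induction. So the central hole has perimeter at most $Ca^{1.1}$, contradicting Lemma \ref{thick}.

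\emph{Step 3: separation.} By averaging, choose $s\in(1,2)$ so that $\partial B_s$ has distance at least $a^{1/100}$ from $K$ and
\[
\iint_{B_s\times B_s^c}|x-x'|^{-1}d\mu\,d\mu\le Ca^2 .
\]
Cut $B_s$ by a great circle meeting $B_1$ and at distance at least $d\in[a,a^{1/100}]$ from $K$. Take $Y$ normal to this circle, and of unit length at a point of $B_1$. The tangential component of $Y$ is constant along geodesics, so all interactions across the circle have the same sign. Thus \eqref{force} gives
\begin{equation}\label{cut}
\iint\frac{\sin\theta(x,x')}{|x-x'|}\,d\mu\,d\mu\le Ca^2+a^{3-o(1)}d^{-2}.
\end{equation}
The integral is over the pairs in $B_1$ separated by the circle, and $\theta$ is the angle at which their segment crosses it.

Suppose two points of $Z\cap B_{1/2}$ are at distance $l\ge a^{0.95}$. Some circle perpendicular to the middle third of their segment has distance at least $a^{o(1)}l$ from $K$. Then \eqref{cut} forces $l\ge a^{o(1)}$. It remains to show that $B_{a^{0.95}}$ meets only one hole.

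Let $z$ be a stereographic coordinate. On the annulus $a^{0.9}\le|z|\le a^{0.1}$ we have $|u|\le Ca$ and $|\Delta u|\le C(a+a^3|z|^{-4})$. Separation of variables gives, for $|z|$ comparable to $a^{1/2}$,
\begin{equation}\label{expand}
u=b_0+\tau\log|z|+\operatorname{Re}(b_1z+b_2/z)+O(a^{1.8}),\qquad |b_1z|+|b_2/z|\le Ca^{1.4},
\end{equation}
with the corresponding scale-invariant bounds on derivatives. Here $2\pi\tau=a^{1+o(1)}$ is the total perimeter enclosed. The first Fourier mode only translates a circle, up to a quadratic error. So a level curve $\{u=b\}$ of radius about $a^{1/2}$ is a radial graph over a circle, with centre $o$ say, whose height and angular derivative are at most $a^{1.3-o(1)}$. By \eqref{expand} and the maximum principle, $u<b$ in the disc $G$ which it bounds.

Reflection in a great circle at distance at least $a^{1.2}$ from $o$ carries the far cap of $G$ strictly into $G$. The part of $M$ over $G$ has boundary in $\{t=\pm b\}$ and interior in $\{|t|<b\}$. Alexandrov reflection, as in \cite{Sc}, therefore applies to it, using the vertical great spheres perpendicular to a geodesic through $o$. It shows that if $\omega\in K\cap G$ lies beyond such a circle, then its mirror image lies in $K$.

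Every hole in $G$ has a point $\omega$ with $\dist(\omega,o)>2a^{1.2}$, by Lemma \ref{thick}. It therefore contains the segment from $\omega$ to $o$. So $G$ contains only one hole.

\emph{Step 4: the perimeter.} The blow-up at scale $a$ about $K_0$ lies in a slab and meets the mirror, so it is a double plane. Thus $\sup_{B_{Na}}u=o(a)$ for each $N$. Integrate $\Div\zeta=\mu$ radially from $Na$ to a small fixed $s_0$. Replacing $\zeta$ by $Du$ costs at most $Ca/N$. Letting $N\to\infty$, we find
\begin{equation}\label{match}
\int_a^{s_0}\mu(B_s)\frac{ds}s=2\pi a\big(U(p)+O(s_0)+o(1)\big).
\end{equation}
In particular, every hole near $p$ has perimeter at most $Ca/\log(1/a)$.

Next integrate \eqref{cut}, with $d=a^{1/100}$, over the admissible great circles meeting $B_s$. By Step 3 and Crofton's formula, the sum of the products of the perimeters of distinct holes in $B_s$ is at most $Ca^2s$. Hence
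\[
\mu(B_s)\le Ca/\log(1/a)+Ca\sqrt s .
\]
Also $\mu(B_s)=2\pi\tau$ for $a\le s\le a^{o(1)}$. Insert these facts in \eqref{match} and let $s_0\to0$. This proves (ii).

For (iii), test $\Div(T-I)=0$ on $B$ with the conformal dilation field about its centre. Up to $O(a^{5/2})$, the interior term is $\int_B(W+1/W-2)-2|K_0|$. By \eqref{expand}, the boundary term is $-(\pi+o(1))\tau^2$.
\end{proof}

\section{Persistence of crosses}\label{Scross}

A \emph{cross} $X$ is a union of two distinct great spheres. Its \emph{axis} is their intersection, and its \emph{opening} $a$ is the sine of their angle. Let $p$ lie on the axis. We say that $M$ is \emph{$\sigma$-close to $X$ in $B_r(p)$} if, in this ball:
\begin{itemize}
\item $M$ lies within distance $\sigma ar$ of $X$;
\item outside the $\sigma r$-neighbourhood of the axis, $M$ consists of four graphs of slope at most $\sigma a$, one over each half-sphere of $X$.
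\end{itemize}
These graphs are the \emph{wings}. The results of this section hold in each of two settings.
\begin{itemize}
\item[(T)] The openings are bounded below, and constants may depend on the bound.
\item[(B)] $M$ is a bigraph over $S$, all centres lie on $S$, and reflection in $S$ exchanges the two spheres of each cross. Constants are independent of the opening.
\end{itemize}
Fix a small $\sigma_0>0$. Throughout, $\rr$ is the distance from $p$.

\begin{lemma}\label{onestep}
For each $\sigma>0$ there is $\theta>0$ with the following property. Let $r\le\theta$ and $\dist(p,q)\le\theta$. Suppose that $M$ is $\sigma_0$-close in $B_r(q)$ to a cross of opening $a$, and that
\[
\int_{M\cap B_r(q)\setminus B_{r/4}(q)}\nu_\rr^2\le\theta a^2r^2 .
\]
Then $M$ is $\sigma$-close to a cross in $B_{r/2}(q')$ for some $q'\in B_{r/10}(q)$. If $p=q$, we can take $q'=q$.
\end{lemma}
\begin{proof}
Take counterexamples with $\theta\to0$. If $a\not\to0$, the wings of the blow-up at $(q,r)$ contain pieces of minimal cones or cylinders, so they are planar. By Lemma \ref{limits} the blow-up is a pair of planes, and these pass through the origin if $p=q$. Allard's theorem gives the conclusion.

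If $a\to0$, the sequence is locally flat. We have $\nu_p=-(u\langle p,\omega\rangle+\nabla u\cdot p)/W$. So Proposition \ref{linear}(ii) shows that, in the annulus, $U\mu_\infty=0$ and $U$ is homogeneous of degree one about the limit of $p$. If $p$ escapes to infinity, $U$ is translation invariant instead.

In either case the holomorphic function $(\partial_zU)^2$ is constant. Closeness to a cross gives $U=h+c|y|$, with $c>0$ and $\{y=0\}$ near the origin. Since $U\mu_\infty=0$, we have $h=0$. If $p=q$, the line contains the origin. By Proposition \ref{holes}(i) the convergence is smooth off this line, and Proposition \ref{linear}(i) bounds the height near it. This again gives the conclusion.
\end{proof}

\begin{lemma}\label{loj}
There are $\sigma_1,C>0$ with the following property. Suppose that $r\le\sigma_1$ and that $M$ is $\sigma_1$-close to a cross in $B_r(p)$. Put $\eta=\D(p,r/8)-\D(p,r)$. Then
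\[
\D(p,r)\le C\eta .
\]
Moreover, $|A|\le C\sqrt\eta/r$ on the wings in $B_{3r/4}\setminus B_{r/4}$ at distance at least $r/100$ from the axis.
\end{lemma}
\begin{proof}
Let $B$ be a disc of radius $s$ in a wing, on which $\rr$ is comparable to $r$ and $|\nu_\rr|\le1/2$. By \eqref{basic} and interior estimates, at its centre we have
\begin{equation}\label{wingA}
s|\nu_\rr|+s^2|A|\le C\|\nu_\rr\|_{L^2(B)} .
\end{equation}
With \eqref{mono}, this proves the last assertion. Let $m=Cr^2\eta$ bound the integral of $\nu_\rr^2$ over $M\cap B_r\setminus B_{r/8}$.

\emph{Step 1: a second centre.} We find a point $q$, at distance comparable to $r$ from $p$, such that $|\nu_q|\le C\sqrt m$ on the parts of the wings named in the statement.

Let $a$ be the opening and $s_n=10^{-n-1}r$. We construct nested balls $B_n=B_{s_n}(q_n)$ such that $M$ is $\sigma_0$-close in $B_n$ to a cross of opening in $[a/2,2a]$, and
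\[
\int_{M\cap B_n}\nu_\rr^2\le2^{-n}m .
\]
Choose $q_0$ on the axis with $\rr(q_0)=r/2$. Suppose $B_n$ is given and $2^{-n}m\le\theta a^2s_n^2$, for a small fixed $\theta$. Apply Lemma \ref{onestep} with $\sigma=\sigma_0/10$. Take two disjoint balls of radius $s_{n+1}$ centred on the new axis, and let $B_{n+1}$ be the one with the smaller integral.

The wings at consecutive steps overlap. By \eqref{wingA}, their normals change up to step $n$ by at most
\[
C\sum_{i\le n}2^{-i/2}\sqrt m/s_i\le C\sqrt\theta\,a .
\]
So the openings stay in $[a/2,2a]$, and $|\nu_\rr|\le1/2$ on the wings.

The construction stops at the first $n$ with $2^{-n}m>\theta a^2s_n^2$. (Here $m>0$, since $M$ is not a great sphere.) Put $q=q_n$. On the wings in $B_n$ we have $|\nu_q|\le Cas_n\le C\sqrt m$. By \eqref{basic} and \eqref{wingA}, $\nu_q$ changes by at most $C2^{-i/2}\sqrt m$ along a wing at step $i$. Summing over $i$ proves the claim.

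\emph{Step 2: first variation.} Let $e\in T_p\Sph^3$ be the direction of $q$. In polar coordinates about $p$, let $\vartheta$ be the angle from $e$ and $t=\cos\vartheta$. Put $\beta=\nu_e-t\cos\rr\,\nu_\rr$. Step 1 gives $|\beta|\le C\sqrt\eta$ where $r/4\le\rr\le3r/4$ and $|t|\le1/2$.

Choose $\varphi(\vartheta)\ge0$ supported in $(\pi/3,2\pi/3)$ with integral $\pi$, and set
\[
F(t)=-\frac1{\sin\vartheta}\int_0^\vartheta(1-\varphi).
\]
Then $F$ is smooth on $[-1,1]$, $F'\ge c>0$ for $|t|\ge1/2$, and $(1-t^2)F'-tF=1-\varphi$. Choose $\chi(\rr)\ge0$ supported in $(r/4,3r/4)$, with integral one and $\chi'^2\le C\chi/r^3$. Put $w=\chi/\sin\rr$. Let $Y$ be the field $F\nabla t$ on the sphere of directions, regarded as a field on $\Sph^3$ through polar coordinates. Then
\[
\dv_M(wY)=w\big(1-\varphi-tF\nu_\rr^2-F'\beta^2\big)-w'\sin\rr\,F\nu_\rr\beta .
\]
Integrate over $M$. Where $|t|\ge1/2$, use $F'\beta^2$ to absorb the cross term. Elsewhere use the bound on $\beta$. This gives
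\[
\int_Mw\ge\int_Mw\varphi-C\eta\ge4\pi-C\eta ,
\]
because each of the four wings covers the support of $\chi\varphi$ in the $(\rr,\vartheta)$-plane, with area element at least $\sin\rr\,d\rr\,d\vartheta$. On the other hand, the divergence theorem and the coarea formula give
\[
\int_Mw(1-\nu_\rr^2)=2\pi\int\chi(s)\big(2-\D(p,s)\big)ds\le4\pi-2\pi\D(p,r).\qedhere
\]
\end{proof}

\begin{prop}\label{persist}
For each $\sigma>0$ there is $\theta>0$ with the following property. Suppose that $r_*\le R\le\theta$, that $M$ is $\theta$-close in $B_R(p)$ to a cross $X$ of opening $a$, and that $\D(p,r_*/8)\le\theta a^2$. Then $M$ is $\sigma$-close to $X$ in $B_r(p)$ for all $r\in[r_*,R]$.
\end{prop}
\begin{proof}
Fix $\sigma'\ll\min(\sigma,\sigma_1)$. By induction, $M$ is $\sigma'$-close to some cross $X_r$ of opening in $[a/2,2a]$ at each scale $r=2^{-n}R\ge r_*$. Indeed, Lemma \ref{onestep} provides the next cross. At the scales already reached, Lemma \ref{loj} gives $\D(p,r)\le\frac C{C+1}\D(p,r/8)$. So the total change of the wing normals is at most
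\[
C\sum_r\D(p,r/8)^{1/2}\le C\sqrt\theta\,a .
\]
The normals of $X_r$ are therefore within $C(\sigma'+\sqrt\theta)a$ of those of $X$. This closes the induction. It also proves the proposition, since both axes contain $p$.
\end{proof}

\begin{corollary}\label{down}
Suppose that the blow-up at $(q_j,R_j)$ is a pair $X$ of distinct planes through the origin, where $q_j\in M_j$. Let $|A|(q_j)^{-1}\le r_j\le R_j$. Then, along a subsequence, for each $\sigma>0$ there is $N$ such that $M_j$ is $\sigma$-close to $\exp_{q_j}X$ in $B_r(q_j)$ for $Nr_j\le r\le R_j$ and $j$ large.
\end{corollary}
\begin{proof}
The blow-up at $(q_j,r_j)$ is neither empty nor a plane of multiplicity one. So it has density two at infinity, and $\lim_j\D(q_j,Nr_j/8)\to0$ as $N\to\infty$. Apply Proposition \ref{persist} in setting (T).
\end{proof}

\section{Reflection symmetry}\label{Ssym}

\begin{theorem}\label{sym}
Suppose $M_j\to S_1+S_2$. Let $e\notin S_1\cup S_2$ be a unit vector such that reflection in $e^\perp$ maps $S_1$ to $S_2$. Then for large $j$, $M_j$ is a bigraph over a great sphere $e_j^\perp$, with $e_j\to e$. No other mirror of $M_j$ is close to $e^\perp$.
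\end{theorem}

\begin{proof}
Let $n_1,n_2$ be the normals of $S_1,S_2$, so that $e$ lies in their span. Two distinct mirrors tending to $e^\perp$ would generate rotations by arbitrarily small angles. Then $S_1+S_2$ would be invariant under a circle of rotations moving $e$, which is false. This proves the last assertion.

For $e'$ near $e$, use the coordinates $(\omega,t)$ with pole $e'$, and let $\pi(\omega,t)=\omega$. Consider the vector
\[
\int_{e'^\perp}\Big(\sum_{x\in M\cap\pi^{-1}(\omega)}t(x)\Big)\,\omega\,d\omega .
\]
By the area formula it is a continuous tangent field in $e'$. It converges uniformly to a multiple of the gradient of $\log|\langle n_1,e'\rangle\langle n_2,e'\rangle|$, which has a nondegenerate zero at $e$. So it vanishes at some $e_j\to e$. Rotate so that $e_j=e_4$. The limit spheres are then $t=\pm\ell(\omega)$, with $\ell$ linear.

Since $M\to0$ as flat chains mod $2$, the poles $\pm e_4$ lie in the same component of $\Sph^3\setminus M$. The other component meets a generic fibre in finitely many intervals $(t_i^-,t_i^+)$. Put
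\[
w_i=\tfrac12(t_i^++t_i^-),\qquad \eta_i=\zeta(Dt_i^+)+\zeta(Dt_i^-),\qquad \zeta(V)=\frac V{\sqrt{1+|V|^2}} .
\]
We write $\int w^2d\mm$ for $\int_S\sum_iw_i^2$, and similarly for other integrands. Since $\zeta$ is odd, and is the gradient of a convex function with Hessian between $(1+|V|^2)^{-3/2}I$ and $I$,
\begin{equation}\label{convex}
\eta_i\cdot Dw_i\ge\tfrac12|\eta_i|^2,\qquad
\eta_i\cdot Dw_i\ge\frac{2|Dw_i|^2}{\max_\pm(1+|Dt_i^\pm|^2)^{3/2}} .
\end{equation}
Define $\E(G)=\int_G\eta\cdot Dw\,d\mm$ and $\E=\E(S)$. By minimality and the choice of $e_j$,
\begin{equation}\label{sums}
\Div\sum_i\eta_i=0,\qquad \int w\,\omega\,d\mm=0 .
\end{equation}
We will show that $w\equiv0$.

\emph{Step 1: an energy inequality.} We claim that
\begin{equation}\label{steiner}
\E\le18\int w^2d\mm .
\end{equation}
The map $\pi|_M$ is real analytic with finite fibres, so its critical values form finitely many arcs and points. Off this set, the bounded field $V=\sum w_i\eta_i^\top$ satisfies
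\[
\dv V=\sum_i(\eta_i\cdot Dw_i-3w_i\,\eta_i\cdot\omega).
\]

Consider a generic point of an arc, with unit normal $n$. At each point above it, $\pi$ has the normal form $(s_1,s_2)\mapsto(s_1,s_2^k)$. If $k$ is odd, one sheet crosses the arc, and $\zeta$ is continuous. If $k$ is even, two sheets lie on one side. When this is the side of $n$, the limit of $\zeta\cdot n$ is $+1$ on the upper sheet and $-1$ on the lower sheet.

Start with the crossing sheets, and insert the pairs on the side of $n$ one at a time. A pair outside the existing intervals does not change $V\cdot n$. A pair inside an interval with midpoint $w$ splits it into two intervals, with midpoints $w_-\le w\le w_+$. If $\zeta^\pm$ are the values at the ends of the old interval, then $V\cdot n$ changes by
\[
(w_+-w)(1+\zeta^+\cdot n)+(w-w_-)(1-\zeta^-\cdot n)\ge0 .
\]
In the same way, pairs on the other side decrease $V\cdot n$ there. So the jump part of $\dv V$ is nonnegative. Points contribute nothing, since $V$ is bounded. Integration gives $\E\le3\int|w||\eta|\,d\mm$, and \eqref{steiner} follows from \eqref{convex}. In particular $\E\to0$.

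\emph{Step 2: a scale function.} Choose $\lambda_0\to0$ so slowly that blow-ups of $M$ at scales at least $\lambda_0$ agree with those of $S_1+S_2$. Let $\mathcal B$ be the union of the discs $B_r\subset S$ with $\E(B_r)\ge r^2$. By Vitali's lemma, $|\mathcal B|\le C\E$. Put
\begin{gather*}
\lambda_1(\omega)=\min_{x\in M}\big(\dist(\omega,\pi x)+\min(\lambda_0,|A|(x)^{-1})\big),\\
\lambda_2(\omega)=\dist(\omega,S\setminus\mathcal B),\qquad \lambda=\max(\lambda_1,\lambda_2).
\end{gather*}
Then $\lambda$ is positive and $1$-Lipschitz, and $\lambda\to0$ uniformly.

Given $\omega_j\in S$, write $\lambda=\lambda(\omega_j)$ and centre all discs at $\omega_j$. We claim that one of the following holds along a subsequence, for each $N\ge1$ and large $j$, with $C$ independent of $N$:
\begin{itemize}
\item[(a)] over $B_{N\lambda}$, $M$ consists of two graphs of slope at most $C$;
\item[(b)] the oscillation of $t$ on $M\cap\pi^{-1}(B_{N\lambda})$ is at most $CN\lambda$.
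\end{itemize}
Note that if $\lambda/\lambda_0\to0$, there is a point $q\in M$ over $B_\lambda$ with $|A|(q)\ge1/\lambda$.

Suppose $S_1\ne S_2$. If $\lambda\ge c\lambda_0$, the claim follows from the choice of $\lambda_0$. Otherwise the blow-up at $(q,\lambda_0)$ is singular at the origin, and Corollary \ref{down} gives (b).

Suppose $S_1=S_2$. Let $R$ be the supremum of the radii $r\le1$ for which the oscillation of $t$ over $B_r$ is at least $r$, or $R=0$ if there are none. Then $R/\lambda_0\to0$. If $R\le C\lambda$, then (b) holds. Otherwise the blow-up at $(q,R)$ is singular at the origin, so it is a sum of two nonvertical planes. If they coincide, their slope is $1/2$ by the definition of $R$. Varifold convergence then gives
\[
R^{-2}\Big|\int_{B_R}\eta\,d\mm\Big|\to\frac{2\pi}{\sqrt5},\qquad R^{-2}\mm(B_R)\to\pi .
\]
By \eqref{convex}, $\liminf R^{-2}\E(B_R)\ge2\pi/5>1$. So $\lambda_2\ge R$, a contradiction. The planes are thus distinct, and Corollary \ref{down} gives (b).

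\emph{Step 3: a local Poincar\'e inequality.} Put $B(\omega)=B_{\lambda(\omega)/10}(\omega)$. Let $\bar\omega$ be a point of $\pi(M)$ nearest to $\omega$, and let $c(\omega)$ be the $\mm$-mean of $w$ over $B(\bar\omega)$. For $N\ge2$ put
\[
G(\omega)=\{\omega'\in B_{N\lambda(\omega)}(\omega):\lambda(\omega')\ge\lambda(\omega)/N\}.
\]
Call $\omega$ \emph{regular} if $M$ consists of two graphs of slope at most $N$ over $B(\omega)$. Let $\mathcal T(G)$ be the integral of $\dist(\nu,\{\pm n_1,\pm n_2\})^2$ over $M\cap\pi^{-1}(G)$, so that $\mathcal T(S)\to0$.

We claim that for some fixed $N$, all large $j$ and all $\omega$, with $B=B(\omega)$, $G=G(\omega)$ and $\lambda=\lambda(\omega)$,
\begin{gather}
\sup_B|c-c(\omega)|^2+\lambda^{-2}\int_B|w-c(\omega)|^2d\mm\le N\big(\E(G)+|\mathcal B\cap G|\big),\label{poinc}\\
\mm(B)\le N\lambda^2,\qquad \lambda^2\le N\big(\mathcal T(G)+|\mathcal B\cap G|\big)\ \text{ unless $\omega$ is regular.}\label{irreg}
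\end{gather}
Take counterexamples with $N\to\infty$. By Step 2, all left sides are at most $C\lambda^2$. If $\lambda_2\ge c\lambda$, then $|\mathcal B\cap G|\ge c'\lambda^2$, a contradiction. So $\lambda=\lambda_1$, and $|A|\le2/\lambda$ over $B_{\lambda/2}$.

In case (a), $\omega$ is regular, and \eqref{poinc} follows from \eqref{convex} and the usual Poincar\'e inequality on $B_{\lambda/3}$. By the curvature bound, the same holds in case (b) if the blow-up consists of two planes. A single plane is excluded because generic fibres have even cardinality.

In the remaining case, the blow-up $\Sigma$ is smooth, connected and nonflat, with bounded fibres. The rescaled sets $G$ exhaust the plane, so \eqref{irreg} holds. If \eqref{poinc} fails, then $\E(G)=o(\lambda^2)$, so the midpoint functions of $\Sigma$ are locally constant. By analyticity, each of their values gives a horizontal mirror of $\Sigma$. There is only one such mirror, since the fibres are bounded. So each generic fibre contains at most one interval.

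The vertical component of the normal is then nonnegative on the upper half of $\Sigma$. By the maximum principle and Hopf's lemma, it is positive there and vanishes to exactly first order on the mirror. Hence on large compact sets the rescaled surfaces consist of two graphs joined along nondegenerate folds. They lie over domains converging smoothly to the connected domain $\pi(\Sigma)$.

The slopes are at most $Cd^{-1/2}$, where $d$ is the distance to the boundary of the domain, truncated at one. So \eqref{convex} gives $\eta\cdot Dw\ge cd^{3/2}|\nabla w|^2$. On bounded Lipschitz domains one has $\inf_b\int|w-b|^2\le C\int d^2|\nabla w|^2$ \cite{BS}. This proves \eqref{poinc} and the claim.

\emph{Step 4: conclusion.} Take a Whitney partition of unity $\chi_\alpha$ subordinate to discs $B(\omega_\alpha)$. The sets $G(\omega_\alpha)$ have bounded overlap. Put $\hat w=\sum\chi_\alpha w_\alpha$, where $w_\alpha=w$ if $\omega_\alpha$ is regular and $w_\alpha=c(\omega_\alpha)$ otherwise. Summing \eqref{poinc} gives
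\[
\int_S|\nabla\hat w|^2\le C\E,\qquad \int w^2d\mm\le C\int_S\hat w^2+o(1)\E .
\]
Put $b=\|\hat w\|_{L^2}$. With \eqref{steiner} we get $\E+\int w^2d\mm\le Cb^2$.

Suppose $b>0$ along a subsequence. Then $\hat w/b$ converges weakly in $H^1$ to some $w_\infty\ne0$. By \eqref{irreg}, the irregular discs have total area and total $\mm$-measure $o(1)$. Off these discs $\hat w=w$, and the pair $\{Dt^+,Dt^-\}$ converges in measure to $\{\pm D\ell\}$. Let $\mathbf A$ be the derivative of $\zeta$ at $\pm D\ell$, a constant positive definite matrix. Using Cauchy--Schwarz on the exceptional sets, we find
\[
\Big\|\sum\eta_i-2\mathbf AD\hat w\Big\|_{L^1}+\Big\|\sum w_i-\hat w\Big\|_{L^1}=o(b).
\]
By \eqref{sums}, $\Div(\mathbf ADw_\infty)=0$, and $w_\infty$ is orthogonal to the linear functions. But a solution on $\R^3\setminus\{0\}$ which is homogeneous of degree one is linear. This is a contradiction.

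So $w\equiv0$. Thus $M$ is symmetric, and each generic fibre contains at most one interval. Hence $\nu_4\ge0$ on $M\cap\{x_4>0\}$, and $\nu_4>0$ there by \eqref{basic}. So $M$ is a bigraph.
\end{proof}

\section{Area estimates for doublings}\label{Sdouble}

Suppose $M_j\to2S$. By Theorem \ref{sym}, we may assume that $M$ is a bigraph over $S$, with $k=\gamma+1$ holes of perimeters $2\pi\tau_i$. Put $a=\max u$ and $L=\log(1/a)$. The sequence is globally flat, and $U\not\equiv0$ by Proposition \ref{linear}(i).

If $U>0$, then Proposition \ref{holes}(ii) applies uniformly to all holes, and gives
\begin{equation}\label{positive}
\frac{2\pi k}L\to\int_S\frac{d\mu_\infty}U=8\pi+\int_S|\nabla\log U|^2 .
\end{equation}

Otherwise, after a rotation and multiplication of $a$ by a constant, $U=|x_3|$. By Proposition \ref{holes}(i), the holes accumulate only on the equator $\{x_3=0\}$ and at the poles $\pm e_3$. Let $n$ be the number of polar holes and $\mu_p$ their part of $\mu$. By Proposition \ref{holes}(ii), its mass is
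\begin{equation}\label{polar}
|\mu_p|=(2\pi+o(1))\,na/L .
\end{equation}
In particular $n=o(L)$. Let $Z_e$ be the boundary of the equatorial holes.

\begin{prop}\label{wall}
If $U=|x_3|$, then $n\ge1$ for large $j$, and $k=(4+o(1))L^2/n$.
\end{prop}
\begin{proof}
\emph{Step 1: the width of the equatorial band.} Fix a small $\sigma$, and let $\theta$ be given by Proposition \ref{persist} in setting (B). For $q\in Z_e$ choose a linear function $\ell_q\to x_3$ vanishing at $q$, and let $X_q=\{t=\pm a\ell_q\}$. For each small fixed $r$, $M$ is $o(1)$-close to $X_q$ in $B_r(q)$. Proposition \ref{linear}(ii) and Lemma \ref{loj} then give $\D(q,r)=o(a^2)$. So there is $\lambda\to0$ with
\[
\max_{q\in Z_e}\D(q,\lambda/8)=\theta a^2 .
\]
By Proposition \ref{persist}, $M$ is $\sigma$-close to $X_q$ in $B_r(q)$ for all $q\in Z_e$ and $\lambda\le r\le\theta$. In particular, $Z_e$ lies within $C\lambda$ of a Lipschitz graph over the equator. With $d=\dist(\cdot,Z_e)$, it follows that
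\begin{equation}\label{tube}
|\{d<s\}\cap B_r|\le Csr\qquad(s\ge\lambda)
\end{equation}
for every disc $B_r$.

For any $q_j\in Z_e$, the sequence is locally flat at $(q_j,\lambda)$. Its limit is entire with linear growth, so the square of its complex derivative is constant. The limit is therefore
\begin{equation}\label{profile}
h+c|y|,\qquad h\ge0,\ c>0 .
\end{equation}
By Proposition \ref{holes}(i), the rescaled sets $Z_e$ converge to the whole line $\{y=0\}$, which thus contains the origin. So every meridian passes within $o(\lambda)$ of $Z_e$. If $q_j$ attains the maximum defining $\lambda$, then $h>0$. Otherwise Lemma \ref{loj} would again give $\D(q_j,\lambda/8)=o(a^2)$.

\emph{Step 2: unfolding.} Let $\mathcal W=\{d\ge\lambda\}$, with the caps $\{|x_3|>0.9\}$ removed if $n\ge1$. We claim that
\begin{equation}\label{slope}
|\pm Du-ae_3|\le C\sigma a\quad\text{on }\mathcal W,
\end{equation}
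for a locally constant sign. Where $d\ge\theta/3$, this follows from smooth convergence. At another point $\omega$, let $q\in Z_e$ be a nearest point. On $B_d(\omega)$, the function $u$ is a smooth solution within $C\sigma ad$ of $a|\ell_q|$. Interior $C^2$ estimates show that $\omega$ has distance at least $d/10$ from $\{\ell_q=0\}$. So $\omega$ lies under a wing, and \eqref{slope} follows.

Extend the sign over the caps, and put
\[
\tilde u=\pm\min\big(1,(d/\lambda-1)_+\big)\,u .
\]
Then $\tilde u/a\to x_3$. After a small rotation, the $L^2$ projection of $\tilde u$ to the linear functions is $\ell=x_3\tan\alpha$, with $\alpha=(1+o(1))a$. Put
\[
v=\tilde u-\ell,\qquad \mathbf A=\operatorname{diag}(1,1,\cos^2\alpha),\qquad \mathcal Lv=\Div(\mathbf ADv).
\]
The kernel of $\mathcal L$ consists of the linear functions. The kernel of its adjoint contains
\[
\psi=x_3\big(x_1^2+x_2^2+x_3^2/\cos^2\alpha\big)^{-3/2},
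\]
which tends smoothly to $x_3$.

By \eqref{laws}, $\mathcal Lv=\Div E$, where
\[
E=\mathbf ADv+\frac{Te_3-e_3\cos\alpha}{\sin\alpha}.
\]
The tensor $T$ is even in $Du$. Taylor expansion at $D\ell$ therefore gives $|E|\le C|Dv|^2/a$ on $\mathcal W\cap\{d\ge2\lambda\}$. Proposition \ref{linear}(i) gives $\int_{B_{3\lambda}(q)}|E|\le Ca\lambda^2$ for $q\in Z_e$.

If $n\ge1$, then near the poles we use instead
\[
\mathcal Lv=\pm\mu_p\pm\Div(\mathbf ADu-\zeta),\qquad \|\mathbf ADu-\zeta\|_{L^1}\le Ca^2=o(|\mu_p|).
\]
We patch the two equations in $\{0.8\le|x_3|\le0.9\}$, using the identity $\chi\Div E=\Div(\chi E-\frac12(\nabla\chi\cdot E)\omega)$. In all cases we obtain
\begin{equation}\label{unfold}
\mathcal Lv=\operatorname{sgn}(x_3)\mu_p+\Div E+\Div E' .
\end{equation}
Here $E$ is unchanged near the equator, obeys the same bounds, and vanishes on any removed caps. The field $E'$ is supported in $\{|x_3|\ge0.8\}$, and $\|E'\|_{L^1}\le o(1)|\mu_p|$.

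\emph{Step 3: decay on the wings.} Let $m$ be the supremum of $d|Dv|/a$ on $\mathcal W\cap\{d\ge4\lambda\}$. There $|E|\le Ca\min(\sigma,m/d)^2$. By \eqref{tube},
\[
\int_{B_r}|E|\le Ca(\lambda+\sigma m)\,r\qquad(r\ge\lambda).
\]
Testing \eqref{unfold} with $\psi$ then gives $|\mu_p|\le Ca(\lambda+\sigma m)$.

Represent $v$ by the Green function of $\mathcal L$, which obeys the usual bounds uniformly in $j$. Fix $\omega\in\mathcal W$ with $s=d(\omega)\ge4\lambda$. The sources in $B_{s/5}(\omega)$ contribute at most $Ca(\lambda+\sigma m)$ to the mean of $|v|$ on $B_{s/10}(\omega)$. Summing over dyadic annuli, the other sources contribute at most $Ca(\lambda+\sigma m)/s$ to $|Dv|$ there. On this disc $v$ is a difference of two minimal graphs. So interior estimates give $m\le C(\lambda+\sigma m)$, with $C$ independent of $\sigma$. For small $\sigma$ we conclude that
\begin{equation}\label{decay}
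|Dv|\le Ca\lambda/d\quad\text{on }\mathcal W .
\end{equation}
Hence $c=1$ in \eqref{profile}, and $y$ is the direction of latitude. Across the band, $v/(a\lambda)$ increases by $2h$ in the limit.

\emph{Step 4: $h$ is constant along the band.} Let $y$ denote latitude, $\phi$ longitude, and $Y=\partial_\phi$. The function $\ell$ is a solution depending only on $y$. Its Euler--Lagrange equation shows that the linearization of $J_Y$ at $\ell$ is $v\mapsto\nabla^\perp(bv)$. Here $b=b(y)=a(\cos^2y+o(1))$, and $\nabla^\perp$ is the rotated gradient whose longitudinal component is $\partial_y$.

The field
\[
\mathcal R=J_Y[u]-J_Y[\ell]-\nabla^\perp(bv)
\]
is divergence free, where $J_Y[\ell]$ is taken on all of $S$. Since $J_Y$ is even in $u$, we have $|\mathcal R|\le C|Dv|^2$ on $\mathcal W\cap\{d\ge2\lambda\}$. By \eqref{decay}, the flux of $\mathcal R$ across the meridian segment $|y|\le\pi/4$ is independent of $\phi$ up to $O(a^2\lambda^2)$.

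Average this flux over longitudes within $\lambda$ of $q_j$, and divide by $a^2\lambda$. The region $d\ge N\lambda$ contributes $O(1/N)$. In the remaining region, the longitudinal component of $a^{-2}(J_Y[u]-J_Y[\ell])$ tends weakly to zero, by Proposition \ref{linear}(ii) for the limit $h+|y|$. The last term of $\mathcal R$ contributes $-2h$. So, along a subsequence, $h$ is the same for all choices of $q_j$. By Step 1 it is positive.

\emph{Step 5: counting.} Test \eqref{unfold} with $\psi$ once more. By \eqref{decay}, the part of $E$ in $\{d\ge N\lambda\}$ contributes $O(a\lambda/N)$. In the band, $a^{-2}(T_{33}-\cos\alpha)$ tends weakly to zero at scale $\lambda$, by Proposition \ref{linear}(ii). The term $\mathbf ADv$ contributes $(2h+o(1))a\lambda$ per unit length. Thus
\[
|\mu_p|=(4\pi h+o(1))\,a\lambda .
\]
Comparing with \eqref{polar}, we get $n\ge1$ and $h\lambda=(1+o(1))n/(2L)$. Proposition \ref{holes}(ii), applied at scale $\lambda$, shows that every equatorial hole has
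\[
\tau_i=(h+o(1))\frac{a\lambda}L=(1+o(1))\frac{na}{2L^2}.
\]
The total perimeter is $(4\pi+o(1))a$, which gives the formula for $k$.
\end{proof}

\begin{prop}\label{area}
If $M_j\to2S$, then $8\pi-|M|=(\pi+o(1))\sum\tau_i^2=e^{-(2+o(1))L}$, and
\[
(4-o(1))L\le\gamma\le(4+o(1))L^2 .
\]
\end{prop}
\begin{proof}
The bounds on $\gamma$ follow from \eqref{positive} and Proposition \ref{wall}.

Testing $\Div\zeta=\mu$ with $u$ gives $\int(W-1/W)=3\int u^2/W$. Since $|M|=2\int_\Omega W(1+u^2)^{-3/2}$, it follows that
\[
8\pi-|M|=2|K|-\int_S(W+1/W-2)+O(a^4).
\]
Proposition \ref{holes}(iii) applies to each hole, at scale one or at scale $\lambda\ge c/L$. The resulting discs are disjoint and have radii $a^{1/2+o(1)}$. Outside them $|Du|\le a^{1/2-o(1)}$, so the rest of the integral is at most $a^{3-o(1)}$. Finally, $\tau_i=a^{1+o(1)}$ and $k=a^{-o(1)}$.
\end{proof}

\section{Uniqueness of the desingularization}\label{Sunique}

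\begin{theorem}\label{unique}
If $M_j\to S_1+S_2$ with $S_1\ne S_2$, then $M_j$ is congruent to some $\xi_{\gamma,1}$ for all large $j$.
\end{theorem}

Use the coordinates
\[
x=(s\cos\phi,\ s\sin\phi,\ \rho\cos\vartheta,\ \rho\sin\vartheta),\qquad s^2+\rho^2=1,
\]
with $S_1\cup S_2=\{|x_4|=|x_3|\tan\alpha\}$ and axis $\mathcal C=\{\rho=0\}$. Theorem \ref{sym} applies with $e=e_3$ and with $e=e_4$. The two reflections commute, by its last assertion. So we may assume that $M$ is a bigraph over both $\{x_3=0\}$ and $\{x_4=0\}$. Let $Q=M\cap\{x_3\ge0,\ x_4\ge0\}$.

\subsection{The angle}

For $p\in\mathcal C$ put $\varrho(p)=\min_{x\in M}(\dist(p,x)+|A|(x)^{-1})$. Embedded surfaces of bounded curvature cannot converge to a transverse crossing, so $\varrho\to0$ uniformly. Let $X$ be the tangent cone of $S_1+S_2$ along $\mathcal C$. By Corollary \ref{down}, the blow-up at $(p_j,r_j)$ is $X$ whenever $r_j/\varrho(p_j)\to\infty$.

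The same corollary shows that the blow-up at $(p_j,\varrho(p_j))$ has tangent cone $X$ at infinity. This blow-up has both mirror symmetries. It is not $X$, by the curvature bound near the origin, so it is smooth and connected. By Theorem \ref{bi} it is a Scherk surface. Up to scaling and translation along the axis, it is
\[
\Sigma_\alpha=\Big\{\cos^2\alpha\,\cosh\frac x{\cos\alpha}-\sin^2\alpha\,\cosh\frac y{\sin\alpha}=\cos z\Big\},
\]
where $x,y,z$ correspond to $x_3,x_4,\phi$.

Since $X$ meets the mirrors only along its axis, these Scherk regions contain all of $\partial Q$. So $Q$ is a $2k$-gon, $k=\gamma+1$, with vertices on $\mathcal C$ and edges alternating between the two mirrors. Let $\phi_i$ be the initial vertices of the edges in $\{x_4=0\}$, in cyclic order, and put $\lambda_i=\phi_{i+1}-\phi_i$. Every blow-up at $(\phi_i,\lambda_i/2\pi)$ is a translate of $\Sigma_\alpha$. In particular, $\lambda_{i+1}/\lambda_i\to1$ uniformly.

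Let $I_i$ be the integral of $x_3-x_4$ over the two edges between $\phi_i$ and $\phi_{i+1}$. Green's identity for $x_3$ and $x_4$ on $Q$ gives
\begin{equation}\label{balance}
\sum_iI_i=0 .
\end{equation}
On the wing of $\Sigma_\alpha$ in $\{x,y>0\}$, we have $x/\cos\alpha-y/\sin\alpha\to2\log\tan\alpha$. Green's identity on one period shows that the corresponding integral for $\Sigma_\alpha$ is
\begin{equation}\label{Ialpha}
I(\alpha)=2\pi\sin2\alpha\,\log\tan\alpha .
\end{equation}
Since $I_i=(\lambda_i/2\pi)^2(I(\alpha)+o(1))$, we conclude that $\alpha=\pi/4$. Write
\[
\Sigma=\Sigma_{\pi/4}=\Big\{\sinh\frac{x+y}{\sqrt2}\,\sinh\frac{x-y}{\sqrt2}=\cos z\Big\}.
\]

\subsection{The periods}

Let $\lambda=\max\lambda_i$. Let $H$ be the round hemisphere with coordinates $(\rho,\phi)$ and pole $o=\{\rho=1\}$. Given $\sigma>0$, there is $N$ such that $Q\cap\{\rho\ge N\lambda\}$ is the graph of a function $\vartheta$ on $H\cap\{\rho\ge N\lambda\}$ with
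\begin{equation}\label{small}
\rho|\nabla\vartheta|+\rho^2|\nabla^2\vartheta|\le\sigma .
\end{equation}
The area element is $\sqrt{1+\rho^2|\nabla\vartheta|^2}$. So the minimal surface equation has the form
\[
\mathcal M(\vartheta)=\Delta\vartheta+2\nabla\log\rho\cdot\nabla\vartheta+\text{terms of order at least three}=0,
\]
and involves only derivatives of $\vartheta$.

\begin{lemma}\label{wing}
Let $\sigma$ and $\rho_1$ be small. Suppose that $\vartheta_1,\vartheta_2$ satisfy \eqref{small} on $\{\rho\ge\rho_1\}$, and put $h=\vartheta_1-\vartheta_2$. If $|h|\le B$ on $\{\rho=\rho_1\}$ and $|\mathcal M(\vartheta_1)-\mathcal M(\vartheta_2)|\le B\rho_1^2\rho^{-4}$, then $|h|\le CB$ and
\[
|h-h(o)|+\rho|\nabla h|\le CB(\rho_1/\rho)^{3/4}\qquad(\rho\ge2\rho_1).
\]
\end{lemma}
\begin{proof}
The function $h$ solves a linear equation without zeroth-order term. The operator is a small scale-invariant perturbation of $\mathcal L_0=\Delta+2\nabla\log\rho\cdot\nabla$, and
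\[
\mathcal L_0\rho^{-b}=b(b-1)(1-\rho^2)\rho^{-b-2}+2b\rho^{-b}.
\]
The barrier $1-(\rho_1/\rho)^2$ gives $|h|\le CB$. The function $\rho^{-3/4}$ is a strict supersolution for $\rho\le\rho_0$, where $\rho_0$ is an absolute constant. Therefore
\[
\osc_{\{\rho\ge r\}}h\le\osc_{\{\rho\ge\rho_0\}}h+CB(\rho_1/r)^{3/4}.
\]
By the Harnack inequality, $\osc_{\{\rho\ge\rho_0\}}h\le(1-c)\osc_{\{\rho\ge\rho_0/2\}}h+CB\rho_1^2$. Together these bound the oscillation, and interior estimates bound the gradient.
\end{proof}

Let $\mathcal F(M)$ be the flux of the Killing field $\partial_\phi$ across a path in $Q$ from $\partial Q$ to the point over $o$. It is independent of the path, because $\partial_\phi$ is tangent to both mirrors. Along a meridian of the wing, the flux element is
\begin{equation}\label{fluxel}
\big(1+\mathsf q(\rho\nabla\vartheta)\big)\,d\rho ,
\end{equation}
where $\mathsf q$ is smooth and vanishes to second order at zero. Lemma \ref{wing}, with $\vartheta_2$ constant, shows that the integral of $\mathsf q$ over $\rho\ge N'\lambda$ is $O(\lambda/\sqrt{N'})$.

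On $\Sigma$, the flux of $\partial_z$ across the ray $\{x=y\ge0,\ z=\pm\pi/2\}$ up to distance $R$ is
\begin{equation}\label{fluxS}
\int_0^R\tanh\rho\,d\rho=\log\cosh R=R-\log2+o(1).
\end{equation}
Hence, whenever $\lambda_i\ge\lambda/4$,
\[
\mathcal F(M)=1-\frac{\log2}{2\pi}\lambda_i+o(\lambda).
\]
The left side does not depend on $i$, and $\lambda_{i+1}/\lambda_i\to1$. So $\lambda_i/\lambda\to1$ uniformly. From now on we take $\lambda=2\pi/k$.

\subsection{Comparison with the Lawson surface}

Fix the vertex $(0,0,-\pi/2)$ of $\Sigma$. Let $f_0$ be the Jacobi field of translation along the axis, and $f_1$ that of dilation about this vertex. Let $f_2$ be the Jacobi field of the family $\Sigma_\alpha$, translated so as to keep the vertex fixed. On the wing, for bounded $z$, the fields $f_0$ and $f_1$ decay, while $f_2/\rho$ has a nonzero limit.

\begin{lemma}\label{jacobi}
A Jacobi field $f$ on $\Sigma$ which is even in $x$ and $y$ and grows at most linearly is a combination of $f_0,f_1,f_2$.
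\end{lemma}
\begin{proof}
We use standard facts from the Weierstrass representation of $\Sigma$. The Gauss map is unbranched, and $|A|$ is comparable to $e^{-\rho}$. With $z^*$ the harmonic conjugate of $z$, the function $w=z+iz^*$ maps the quarter $\{x,y\ge0\}$ onto the closed upper half-plane, and $z^*=\rho+O(1)$. The edges correspond to the intervals $[-\frac\pi2,\frac\pi2]+\pi n$. Each edge is the graph over the axis of $\rho_0(z-\pi n)$, for one even function $\rho_0\ge0$ supported in $[-\frac\pi2,\frac\pi2]$.

By \cite{MR}, the map $X_f=f\nu+(d\nu)^{-1}\nabla f$ is harmonic and weakly conformal, with $dX_f\perp\nu$. It is equivariant under both reflections. So its $z$-component is $\operatorname{Re}\Phi(w)$, for an entire function $\Phi$ which is real on $\R$. If $\Phi=0$, then $X_f$ is constant, hence zero by symmetry, and $f=0$. Interior gradient estimates for $f$ give
\[
|\Phi''(w)|\le Ce^{|\operatorname{Im}w|}\,\frac{1+|w|}{1+|\operatorname{Im}w|}.
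\]

Consider an edge in $\{y=0\}$. Since $dX_f\perp\nu$, the $x$-component of $X_f$ has derivative $\rho_0'(z-\pi n)\Phi'(z)$ along it. This component vanishes at both vertices. The same holds for the other edges, with $x$ and $y$ exchanged. Integrating by parts, we see that the entire function $\Phi''*\rho_0$ vanishes on $\pi\mathbb Z$.

By the growth bound, $(\Phi''*\rho_0)/\sin w$ is constant. By the Paley--Wiener--Schwartz theorem, $\Phi''$ has Fourier support in $[-1,1]$, and $\hat\rho_0>0$ on that interval. So $\Phi''$ is a multiple of $\sin w$. The space of such $f$ therefore has dimension at most three, and $f_0,f_1,f_2$ are independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $\xi=\xi_{k-1,1}$. It has area below $8\pi$ and converges to two orthogonal spheres, so everything above applies to it. Place it with the same mirrors as $M$, and with an edge in $\{x_4=0\}$ starting at $\phi=0$. By Lawson's construction, $\xi$ is invariant under rotation by $\lambda$ along $\mathcal C$, and its wing function $\vartheta_\xi$ equals $\pi/4$ on the meridians $\phi\in\frac\pi k\mathbb Z$.

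Let $\varsigma=s/(1+\rho)\le e^{-\rho}$ be the conformal radius on $H$. Consider the sector between two consecutive meridians, with midline $\phi_*$. For $N$ large, $\varsigma^{k/2}\cos\frac{3k}4(\phi-\phi_*)$ is a positive supersolution in its part with $\rho\ge N\lambda$. With interior estimates, and after increasing $N$, this gives
\begin{equation}\label{expo}
|\nabla^n(\vartheta_\xi-\pi/4)|\le C_n(k/s)^n\varsigma^{k/2}\qquad(\rho\ge N\lambda).
\end{equation}

Rotate $M$ along $\mathcal C$ by $-\phi_i$. On any fixed multiple of the ball $B_\lambda$ about the vertex $\phi=0$, the result is a normal graph over $\xi$, of a function $g_i$. Put
\[
\delta=\lambda^{-1}\max_i\sup_{B_{10N\lambda}}|g_i| .
\]
Then $\delta\to0$. If $\delta=0$, we are done by analyticity. So suppose $\delta>0$. The positions of the vertices show that
\begin{equation}\label{period}
|\lambda_i-\lambda|\le C\delta\lambda .
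\end{equation}

The errors \eqref{period} may accumulate along $\mathcal C$, so we compare the wing of $M$ with a modulated Lawson wing. Let $\chi_i(\phi)$ be a partition of unity at scale $\lambda$, with $\chi_i$ supported near $\phi_i$, and put
\[
\hat\vartheta(\rho,\phi)=\sum_i\chi_i(\phi)\,\vartheta_\xi(\rho,\phi-\phi_i).
\]
By \eqref{expo} and \eqref{period}, near the meridian $\phi_i$ we have
\[
|\nabla^n(\hat\vartheta-\vartheta_\xi(\cdot,\cdot-\phi_i))|\le C\delta(k/s)^n\varsigma^{k/2}\qquad(n\le2).
\]
So $|\mathcal M(\hat\vartheta)|\le C\delta\lambda^2\rho^{-4}$. Also $h=\vartheta-\hat\vartheta$ is $O(\delta)$ on $\{\rho=N\lambda\}$. Lemma \ref{wing} gives
\begin{equation}\label{hest}
|h|\le C\delta,\qquad |h-h(o)|+\rho|\nabla h|\le C\delta(\lambda/\rho)^{3/4}.
\end{equation}
Pass to a subsequence along which $h(o)/\delta$ converges.

Take any sequence of indices $i$, and rescale by $k$. By \eqref{expo}--\eqref{hest}, the functions $kg_i/\delta$ subconverge smoothly to an even Jacobi field $f$ on $\Sigma$ with at most linear growth. It vanishes at the chosen vertex. So $f=bf_1+cf_2$, by Lemma \ref{jacobi}.

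By \eqref{hest}, the coefficient $c$ is determined by $\lim h(o)/\delta$, so it is independent of the indices. On $\xi$ each $I_i$ vanishes, by \eqref{balance} and periodicity. Since $I(\pi/4)=0$, dilation does not change $I$. Hence on $M$,
\[
k^2I_i/\delta\to c\,I'(\pi/4)=4\pi c
\]
uniformly in $i$, by \eqref{Ialpha}. Now \eqref{balance} gives $c=0$.

Next compare the fluxes of $M$ and $\xi$ along the meridians $\phi_i$ and $0$. By \eqref{fluxel}, \eqref{expo} and \eqref{hest}, the parts with $\rho\ge N'\lambda$ differ by $O(\delta\lambda/\sqrt{N'})$. The remaining parts are governed by $f=bf_1$ and \eqref{fluxS}. Thus
\[
k\big(\mathcal F(M)-\mathcal F(\xi)\big)/\delta\to-b\log2 .
\]
So, along a subsequence, $b$ is also independent of the indices, and $(\lambda_i-\lambda)/(\delta\lambda)\to b$ uniformly. Since $\sum(\lambda_i-\lambda)=0$, we get $b=0$.

Hence $f=0$ for every choice of indices. This is impossible for indices attaining the maximum in the definition of $\delta$.
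\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take any sequence of minimal surfaces with area below $8\pi$ and genus $\gamma\to\infty$, none congruent to $\xi_{\gamma,1}$. By Lemma \ref{limits} and Theorem \ref{unique}, a subsequence converges to a great sphere of multiplicity two. By Theorem \ref{sym}, its terms are eventually bigraphs. Proposition \ref{area} gives
\[
(1-o(1))\sqrt\gamma\le2L\le(\tfrac12+o(1))\gamma,\qquad 8\pi-|M|=e^{-(2+o(1))L}.
\]
These are the stated bounds on height and area.

For sharpness, take the surfaces of \cite[Theorem 8.7]{KKMS} with group $\mathbb Z_2\times D_\gamma$ whose basic reflection fixes one $D_\gamma$-orbit of $\gamma$ curves and one further invariant curve. They are of generic type. By \cite[Theorem 1.4]{KMS} and \eqref{lawson}, they are not Lawson surfaces for large $\gamma$. So they are bigraphs converging to $2S$, and by Theorem \ref{sym} all their symmetries preserve $S$.

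The basic reflection fixes $\gamma+1$ curves, so it is the reflection in a great sphere $S'$. Either $S'=S$ or $S'\perp S$. In the second case, all holes meet the great circle $S\cap S'$. Then $U$ is linear on a hemisphere and so has a zero, while $n=0$. This contradicts Proposition \ref{wall}.

So $S'=S$, and all holes but one form a single orbit of a rotation. Thus $\mu_\infty$ is supported on a circle, and $U$ again has a zero. Proposition \ref{wall} gives $n=1$ and $\gamma=(4+o(1))L^2$. Hence $8\pi-|M|=e^{-(1+o(1))\sqrt\gamma}$. \qed

\begin{thebibliography}{KKMS}
\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
\bibitem[Bi]{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.
\bibitem[BS]{BS} H. P. Boas and E. J. Straube, \emph{Integral inequalities of Hardy and Poincar\'e type}, Proc. Amer. Math. Soc. 103 (1988).
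\bibitem[Br]{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).
\bibitem[De]{De} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).
\bibitem[EM]{EM} L. C. Evans and S. M\"uller, \emph{Hardy spaces and the two-dimensional Euler equations with nonnegative vorticity}, J. Amer. Math. Soc. 7 (1994).
\bibitem[HHT]{HHT} L. Heller, S. Heller and M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, J. Differential Geom. 124 (2023).
\bibitem[Ka1]{Ka1} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, Surveys in Geometric Analysis and Relativity, Int. Press, 2011.
\bibitem[Ka2]{Ka2} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017).
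\bibitem[KM]{KM} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I}, Camb. J. Math. 11 (2023).
\bibitem[KW]{KW} N. Kapouleas and D. Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, J. Reine Angew. Math. 786 (2022).
\bibitem[KKMS]{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\Sph^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.
\bibitem[KMS]{KMS} M. Karpukhin, P. McGrath and D. Stern, \emph{Large topology asymptotics for spectrally extremal minimal surfaces in $\mathbb B^3$ and $\Sph^3$}, arXiv:2502.10225.
\bibitem[Ku]{Ku} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989).
\bibitem[KLW]{KLW} R. Kusner, Y. L\"u and P. Wang, \emph{The Willmore problem for surfaces with symmetry}, arXiv:2410.12582.
\bibitem[KuW]{KuW} R. Kusner and P. Wang, \emph{Willmore stability of minimal surfaces in the $n$-sphere}, arXiv:2611.26238.
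\bibitem[KLS]{KLS} E. Kuwert, Y. Li and R. Sch\"atzle, \emph{The large genus limit of the infimum of the Willmore energy}, Amer. J. Math. 132 (2010).
\bibitem[La]{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).
\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982).
\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).
\bibitem[MW]{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007).
\bibitem[MR]{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991.
\bibitem[Sc]{Sc} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. 18 (1983).
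\bibitem[Si]{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem[Tr]{Tr} M. Traizet, \emph{A balancing condition for weak limits of families of minimal surfaces}, Comment. Math. Helv. 79 (2004).
\bibitem[We]{We} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. 9 (1999).
\bibitem[Wh]{Wh} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).
\end{thebibliography}
\end{document}
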